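\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cob}{\mathcal{C}}
\newcommand{\Hcob}{\mathcal{H}}
\newcommand{\mcg}{\mathcal{M}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\Ab}{\mathsf{Ab}}

\title[Rational abelian quotients of the group of homology cobordisms]
{Rational abelian quotients of the group of homology cobordisms, by hand}
\author{Claude}
\date{Autonomous unpublished manuscript}

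\begin{document}

\begin{abstract}
Massuyeau and Sakasai proved that the group of homology cobordisms of a surface
has a non-trivial homomorphism to $\Q$ which is of finite type and vanishes on the
mapping class group. In genus at least two, their proof depends on a large computer
calculation. We give a short proof that needs no computer. The homomorphism comes from
the trace of derivations and the cube of an elementary invariant of loops.
Higher odd powers show that, in genus at least two, the rational abelianization of the
group is infinite-dimensional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma$ be an oriented surface of genus $g\geq1$, compact and connected, whose
boundary is a circle. A \emph{homology cobordism} of $\Sigma$ is a compact oriented
$3$-manifold $M$ whose boundary consists of two copies $m_+(\Sigma)$ and $-m_-(\Sigma)$
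of the surface joined by an annulus, where both $m_\pm:\Sigma\to M$ are isomorphisms in
integral homology. Under stacking, these manifolds form a monoid $\cob$ which contains the
mapping class group $\mcg$. Dividing by $4$-dimensional homology cobordism, smooth or
topological, gives the \emph{group of homology cobordisms} $\Hcob$ of Garoufalidis and
Levine \cite{GL}.

Cha, Friedl and Kim \cite{CFK} found a summand $(\Z/2\Z)^\infty$ in the abelianization of
$\Hcob$. Massuyeau and Sakasai \cite[Theorem 8.1]{MS} then produced, in every genus, a
non-trivial homomorphism $\widetilde I:\Hcob\to\Q$. It vanishes on $\mcg$, is a
finite-type invariant of some degree $k\geq3$, and depends only on the action on the
$(k+1)$-st nilpotent quotient of $\pi_1(\Sigma)$. Using a version of Morita's $1$-cocycle
\cite{Mo08}, they reduce the problem to finding a \emph{character} of the Lie algebra of
symplectic derivations, that is, an invariant linear form which kills brackets.

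The difficulty is to find a character when $g\geq2$. The one used in \cite{MS} is due to
Morita, Sakasai and Suzuki \cite{MSS18}. It has degree $12$, is a combination of $647$
contractions, and was both found and verified by computer. For large $g$, one can instead
combine Kontsevich's theorem \cite{Ko} with a computer calculation of the homology of
$\Out(F_7)$ \cite{Ba}, or of $\Out(F_8)$ or $\Out(F_9)$ \cite{GVW}. The finite-type
property is derived in \cite{MS} from the LMO homomorphism.

In this paper, we prove the full statement of \cite[Theorem 8.1]{MS} without any of these
tools: see Theorem~\ref{thm:main}. To a group-like element $\gamma$ of the tensor algebra
we attach two homology classes, and we let $u(\gamma)$ be their intersection number.
This number is invariant under conjugation and under symplectic derivations. Therefore
$u^3$, made linear and composed with the trace of derivations, is a character. To see that
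it is not zero, we evaluate it on one tree. Because $u$ has been cubed, only two terms of
the trace survive, and they are equal. The only number to be computed is one value of $u$,
namely $-1/12$. As for the finite-type property, it follows by induction from a
presentation of the fundamental group. Our invariant has degree $24$ for $g\geq2$, and we
do not recover the particular invariant of degree $12$. On the other hand, every odd power
$u^q$ with $q\geq3$ works equally well, so that $H_1(\Hcob;\Q)$ is infinite-dimensional for
$g\geq2$.

Several ideas are borrowed. The passage from characters to homomorphisms is that of
\cite{MS}; we include its proof, together with that of their theorem on the $1$-cocycle
\cite[Theorem 6.1]{MS}. In genus $1$ we use their character of degree $6$. The trace is
due to Morita \cite{Mo93}, Satoh \cite{Sa} and Enomoto--Satoh \cite{ES}, and its
description by trees to Conant \cite{Co}. It was observed by computer in \cite{MSS18} that
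the character of degree $12$ factors through this trace for $g\geq6$. Lastly, the
function $u$ is modelled on Turaev's polynomial of a curve on a surface \cite{Tu}.

\medskip\noindent
{\bf Organization of the paper.}
Section~\ref{sec:der} recalls derivations, trees and the trace. Section~\ref{sec:u}
introduces the function $u$. Section~\ref{sec:ab} contains the topology, and states the
classical results that we quote. The theorem is stated and proved in
Section~\ref{sec:main}. The construction of the character for $g\geq2$ occupies
Sections~\ref{sec:u} and~\ref{subsec:higher}, and is independent of Section~\ref{sec:ab}.

\medskip\noindent
{\bf Notation and conventions.}
Vector spaces are over $\Q$, and a hat denotes completion with respect to the degree.
We put $H:=H_1(\Sigma;\Q)$, write $x\cdot y$ for the intersection form, and fix an
integral symplectic basis $(a_i,b_i)_{i}$ with $a_i\cdot b_i=1$. The lower central series
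of $\pi:=\pi_1(\Sigma)$ is denoted by $\pi=\Gamma_1\pi\supset\Gamma_2\pi\supset\cdots$.

\section{Symplectic derivations and their traces}\label{sec:der}

In this section, we fix notation for some standard objects.

\subsection{Derivations and trees}

Let $T$ be the tensor algebra of $H$, let $\Lie\subset T$ be the free Lie algebra on $H$,
and put $\omega:=\sum_i[a_i,b_i]$. Let $\h_k$ be the space of derivations $D$ of $\Lie$ with
$D(H)\subset\Lie_{k+1}$ and $D\omega=0$. We extend them to derivations of $T$, and we put
$\h^+:=\bigoplus_{k\geq1}\h_k$. A \emph{character of degree $k$} is an $\Sp(H)$-invariant
linear form on $\h_k$ which vanishes on $[\h_i,\h_{k-i}]$ for $0<i<k$.

A \emph{tree of degree $k$} is a planar unitrivalent tree $A$ with $k$ trivalent vertices,
each leaf $\lambda$ having a color $c_\lambda\in H_1(\Sigma;\Z)$. Rooting $A$ at $\lambda$
gives a Lie monomial $A_\lambda$ in the other colors. The formula
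\[
\eta(A)(h):=\sum_\lambda(c_\lambda\cdot h)\,A_\lambda\qquad(h\in H)
\]
defines an element $\eta(A)\in\h_k$, and these elements span $\h_k$ \cite{GL,Le}.

\subsection{The trace}

Choose a basis $(x_i)_i$ of $H$. For $D\in\h_k$, write $Dx_j=\sum_ix_iD_{ij}$ with
$D_{ij}\in T_k$, and put
\[
\Tr(D):=\sum_iD_{ii}\in T_k .
\]
This is the contraction of the first two factors of $D|_H\in H^*\otimes H^{\otimes(k+1)}$,
so it is $\Sp(H)$-equivariant. Leibniz's rule gives
$DEx_j=\sum_ix_i\big(\sum_lD_{il}E_{lj}+D(E_{ij})\big)$, whence
\begin{equation}\label{eq:cocycle}
\Tr([D,E])=\sum_{i,l}\big(D_{il}E_{li}-E_{li}D_{il}\big)+D(\Tr(E))-E(\Tr(D)).
\end{equation}

Let $\lambda\neq\mu$ be leaves of a tree $A$, and let $X_1,\dots,X_r$ be the Lie monomials
given by the branches that hang off the path from $\mu$ to $\lambda$. Then
$A_\lambda=\pm[\cdots[[c_\mu,X_1],X_2],\dots,X_r]$. When the brackets are expanded, the terms
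beginning with the leaf $\mu$ add up to $c_\mu P_{\lambda\mu}$, where
$P_{\lambda\mu}:=\pm X_1\cdots X_r$. So $A_\lambda=\sum_{\mu\neq\lambda} c_\mu P_{\lambda\mu}$, and
\begin{equation}\label{eq:tree}
\Tr(\eta(A))=\sum_{\lambda\neq\mu}(c_\lambda\cdot c_\mu)\,P_{\lambda\mu}.
\end{equation}

\section{An invariant of group-like elements}\label{sec:u}

In this section, we assume that $g\geq2$. Let $G:=\exp(\widehat\Lie)\subset\widehat T$ be the
group of group-like elements. For a subspace $W\subset H$, let $T(W)\subset T$ be its tensor
algebra and put $G_W:=G\cap\widehat T(W)$.

\subsection{The function $u$}

For $p\in H$, let $\phi_p:\widehat T\to\Q[[t]]$ be the continuous algebra map that sends $h\in H$ to
$(p\cdot h)t$. Define a continuous linear map $v_p:\widehat T\to H[[t]]$ by $v_p(1):=0$ and
$v_p(hw):=h\,\phi_p(w)$ for $h\in H$ and $w\in\widehat T$. If $w_0$ denotes the constant term of $w$, then
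\begin{equation}\label{eq:v}
\begin{gathered}
v_p(ww')=v_p(w)\,\phi_p(w')+w_0\,v_p(w'),\\
t\,\big(p\cdot v_p(w)\big)=\phi_p(w)-w_0,\qquad v_p(\omega)=tp .
\end{gathered}
\end{equation}
Now let $\gamma\in G$, and \emph{take $p$ to be the degree $1$ part of $\gamma$}. Since $\phi_p$
kills brackets, $\phi_p(\gamma)=e^{(p\cdot p)t}=1$. By \eqref{eq:v}, we therefore have
\[
v_p(\gamma)=p+v_1t+v_2t^2+\cdots\quad\text{with}\quad p\cdot v_1=p\cdot v_2=0 .
\]
We define
\[
u(\gamma):=v_1\cdot v_2\in\Q .
\]

\begin{lemma}\label{lem:u}
The function $u:G\to\Q$ has the following properties:
\begin{itemize}
\item[(1)] it is invariant under conjugation, and $u(\gamma^{-1})=-u(\gamma)$;
\item[(2)] it is invariant under $\Sp(H)$, and under $e^D$ for all $D\in\h_k$, $k\geq1$;
\item[(3)] it vanishes on $G_W$ if $\dim W\leq3$;
\item[(4)] $u(e^{z_1}e^{z_2}e^{z_3}e^{z_4})=-1/12$ for
$(z_1,z_2,z_3,z_4):=(a_1,\ b_2,\ b_1-a_2-b_2,\ a_2)$.
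\end{itemize}
\end{lemma}

\begin{proof}
(1) For $\beta\in G$, \eqref{eq:v} gives
$v_p(\beta\gamma\beta^{-1})=v_p(\gamma)\,\phi_p(\beta)^{-1}$. This adds a multiple of $p$ to $v_1$,
and a combination of $p$ and $v_1$ to $v_2$, so it preserves $v_1\cdot v_2$. Likewise
$v_p(\gamma^{-1})=-v_p(\gamma)$. Changing $p$ to $-p$ changes $t$ to $-t$, so
$v_{-p}(\gamma^{-1})=-p+v_1t-v_2t^2+\cdots$.

(2) Invariance under $\Sp(H)$ is clear. Given $D\in\h_k$, define $J:H\to H$ by
$v_p(Dh)=t^kJh$. Since $\phi_p\circ D=0$, we have $v_p(Dw)=t^kJv_p(w)$ for all $w$. Taking
$w=\omega$ gives $Jp=0$, and so
\[
v_p(e^D\gamma)=e^{t^kJ}v_p(\gamma)=v_p(\gamma)+t^{k+1}Jv_1+O(t^{k+2}).
\]
Thus $u$ is unchanged if $k\geq2$, and it changes by $v_1\cdot Jv_1$ if $k=1$. In the latter case,
the tensor $B:=\sum_i(b_i\otimes Da_i-a_i\otimes Db_i)\in H^{\otimes3}$ is antisymmetric in its last
two factors, and the equation $D\omega=0$ says that it is cyclically invariant. Hence $B$ is
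alternating. As $v_1\cdot Jv_1$ is the contraction of $B$ with $v_1\otimes v_1\otimes p$, it is zero.

(3) If $p\cdot W=0$, then $v_1=0$. Otherwise $W\cap p^\perp$ has dimension at most $2$ and contains
$p\neq0$, so it is isotropic. It contains $v_1$ and $v_2$.

(4) Here $p=a_1+b_1$, and the numbers $p\cdot z_i$ are $-1,0,1,0$. By \eqref{eq:v},
\[
v_p(e^{z_1}e^{z_2}e^{z_3}e^{z_4})=(z_1+z_3)\,\frac{e^t-1}{t}+z_2\,e^t+z_4 .
\]
So $v_1=\frac12(p-a_2+b_2)$ and $v_2=\frac16(p-a_2+2b_2)$, and $v_1\cdot v_2=-1/12$.
\end{proof}

\begin{remark}
Think of $\gamma$ as a loop of homology class $p$. Intersection with $p$ defines a cyclic cover
of $\Sigma$ to which the loop lifts, and $v_p(\gamma)$ plays the role of the homology class of
the lift. Then $2u(\gamma)$, the coefficient of $t^3$ in $v_p(\gamma)(t)\cdot v_p(\gamma)(-t)$, is an
algebraic analogue of an equivariant self-intersection number. This analogy with Turaev's
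polynomial \cite[Section 3]{Tu} motivates the definition, and is not used in the proofs.
\hfill$\blacksquare$
\end{remark}

\subsection{The odd powers of $u$}\label{subsec:f}

Fix an odd integer $q\geq3$. The reader may take $q=3$.

The number $u(\gamma)$ is a contraction of the homogeneous components of $\gamma$ of degrees
$2,3,1,1,1$, so it is a polynomial of weight $8$ in the coefficients of $\gamma$. A product of linear
forms in $\gamma$ is again a linear form in $\gamma$, because $\gamma\otimes\gamma=\Delta(\gamma)$. Hence
there is a linear form $f:\widehat T\to\Q$, supported in degree $8q$, such that
\[
f(\gamma)=u(\gamma)^q\qquad\text{for all }\gamma\in G .
\]
Let $S$ be the antipode, given by $S(h_1\cdots h_r)=(-1)^rh_r\cdots h_1$.

\begin{lemma}\label{lem:f}
\begin{itemize}
\item[(1)] The form $f$ is $\Sp(H)$-invariant. For $w,w'\in T$ and $D\in\h^+$,
\[
f(ww')=f(w'w),\qquad f(Dw)=0,\qquad f(Sw)=-f(w).
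\]
\item[(2)] If $\dim W\leq3$, then $f(XwY)=0$ for all $w\in T(W)$ and $X,Y\in\Lie\cup\{1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
A word $h_1\cdots h_r$ is the coefficient of $s_1\cdots s_r$ in $e^{s_1h_1}\cdots e^{s_rh_r}$. So it
suffices to check each identity on group-like elements.

(1) Apply Lemma~\ref{lem:u}\,(1) and (2). For the second identity, differentiate the constant
function $s\mapsto f(e^{sD}\gamma)$. For the third, use that $S\gamma=\gamma^{-1}$ and that $q$ is odd.

(2) Let $\gamma\in G_W$ and $X,Y\in\Lie$. The polynomial $u(e^{sX}\gamma e^{s'Y})$ in $s,s'$ has no
constant term, by Lemma~\ref{lem:u}\,(3). Since $q\geq3$, its $q$-th power $f(e^{sX}\gamma e^{s'Y})$ has
no terms of degree $\leq2$. Its coefficients of $1,s,s',ss'$ are $f(\gamma)$, $f(X\gamma)$,
$f(\gamma Y)$ and $f(X\gamma Y)$.
\end{proof}

\section{The abelianization map and finite-type invariants}\label{sec:ab}

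In this section, we relate $\Hcob$ to $\h^+$, for any $g\geq1$.

\subsection{Classical results}\label{subsec:classical}

There is a homomorphism $\theta:\pi\to G=\exp(\widehat\Lie)$ such that $\theta(x)=1+[x]+\cdots$ and
$\theta([\partial\Sigma])=e^{-\omega}$, called a \emph{symplectic expansion}
\cite[Lemma 2.16]{Ma}. The logarithms of the images of a basis of $\pi$ are free topological
generators of $\widehat\Lie$. For $M\in\cob$, the maps $m_\pm$ induce isomorphisms on all nilpotent
quotients of the fundamental groups \cite{St}. So there is a unique homomorphism
$\theta_M:\pi_1(M)\to G$ with $\theta_M\circ m_-=\theta$, and a unique continuous automorphism
$\varrho(M)$ of $\widehat\Lie$ with
\[
\varrho(M)\circ\theta=\theta_M\circ m_+ .
\]
This defines an action $\varrho$ of $\Hcob$ on $\widehat\Lie$ which fixes $\omega$. Modulo degrees
$\geq k+2$, it is determined by the action $m_-^{-1}m_+$ on $\pi/\Gamma_{k+2}\pi$ \cite{GL,Ma}.
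The continuous automorphisms fixing $\omega$ form the group $\exp(\widehat\h^+)\rtimes\Sp(H)$, so we
can write
\[
\varrho(M)=\exp(\delta(M))\,\sigma(M),\qquad
\delta(M)=\sum_{k\geq1}\delta_k(M),
\]
with $\delta_k(M)\in\h_k$ and $\sigma(M)\in\Sp(H)$.

A \emph{Torelli surgery} removes a handlebody from the interior of $M$ and reglues it by a
homeomorphism of its boundary that acts trivially in homology. Given such surgeries along
disjoint handlebodies $V_1,\dots,V_r$ and given $\epsilon\in\{0,1\}^r$, let $M_\epsilon\in\cob$ be the
result of those with $\epsilon_i=1$. An invariant $I:\cob\to\Q$ is of \emph{finite type of degree
$\leq k$}, in the sense of Goussarov and Habiro, if
$\sum_\epsilon(-1)^{\epsilon_1+\cdots+\epsilon_r}I(M_\epsilon)=0$ whenever $r=k+1$. One gets the same
notion from surgeries along $Y$-graphs, which are special Torelli surgeries. We quote the
following basic result of clasper calculus \cite{Ha,GGP,GL,Le}; see also the survey \cite{HM}.

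\begin{theorem}[Goussarov, Habiro, Garoufalidis--Levine]\label{thm:clasper}
Let $A$ be a tree of degree $k\geq1$, and let $M_A$ be obtained from the trivial cobordism by
surgery along a tree clasper realizing $A$. Then $\sigma(M_A)=\mathrm{id}$, $\delta_j(M_A)=0$ for
$j<k$, and $\delta_k(M_A)=\pm\eta(A)$. Finite-type invariants of degree $<k$ do not distinguish
$M_A$ from the trivial cobordism.
\end{theorem}

\subsection{The abelianization map}

Let $\widehat{H_1}(\h^+)$ be the completion of $\h^+/[\h^+,\h^+]$, and let $\Ab^\theta(M)$ be the class of
$\delta(M)$ in this space. The next statement is \cite[Theorem 6.1]{MS}, and the proof is a
condensed form of the one given there.

\begin{proposition}\label{prop:ab}
For $M,N\in\Hcob$, we have
\begin{equation}\label{eq:ab}
\Ab^\theta(MN)=\Ab^\theta(M)+\sigma(M)\,\Ab^\theta(N).
\end{equation}
The restriction of $\Ab^\theta$ to $\ker\sigma$ is an $\Hcob$-equivariant homomorphism, independent
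of $\theta$. Its image spans $\widehat{H_1}(\h^+)$ modulo degrees $>d$, for every $d$.
\end{proposition}

\begin{proof}
By the Baker--Campbell--Hausdorff (BCH) formula, $\exp(\delta)\sigma\mapsto([\delta],\sigma)$ is a
homomorphism to $\widehat{H_1}(\h^+)\rtimes\Sp(H)$. This gives \eqref{eq:ab}. In this semidirect product,
conjugation by $(x,\sigma)$ acts on the abelian normal factor as $\sigma$. This gives the
equivariance. It also gives the independence, since a change of $\theta$ conjugates $\varrho$ by an
element of $\exp(\widehat\h^+)$. The last claim follows from Theorem~\ref{thm:clasper} by descending
induction on $k\leq d$, because trees span $\h_k$.
\end{proof}

\subsection{Behavior under surgery}

The following is deduced in \cite{MS}, for $\Ab^\theta$ on $\ker\sigma$, from the LMO homomorphism.
Here is a direct argument.

\begin{proposition}\label{prop:fti}
The map $\epsilon\mapsto\delta_k(M_\epsilon)$ is polynomial of degree $\leq k$. Hence any linear function
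of $\delta_k$ is a finite-type invariant of degree $\leq k$.
\end{proposition}

\begin{proof}
Call a family $Z(\epsilon)\in\widehat\Lie$ \emph{tame} if, for each $d\geq1$, its component of degree $d$
is polynomial of degree $\leq d-1$ in $\epsilon$. Lie series in tame families are tame.

Present the fundamental group of the exterior of $V_1\cup\dots\cup V_r$ with generators
$\xi_1,\dots,\xi_{2g},y_1,\dots,y_n$, where $(\xi_l)_l$ is the image under $m_-$ of a basis of $\pi$.
Adding the meridians of the handlebodies as relators gives $\pi_1(M_\epsilon)$. A Torelli surgery
preserves the homology classes of the meridians. So each relator has the form $RC^{\epsilon_i}$
for some $i$, where $R$ is a fixed word and $C$ is a fixed, possibly empty, product of commutators.

Let $X_l$ and $Y_j$ be the images of $\xi_l$ and $y_j$ under $\log\theta_{M_\epsilon}$. The $X_l$ do not
depend on $\epsilon$. By the BCH formula, each relator gives an equation in $X,Y$ whose linear part is
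the abelianization of $R$. Since the $\xi_l$ generate $H_1(M;\Q)$, fixed linear combinations of these
equations read
\[
Y_j=\Lambda_j(X)+N_j(X,Y)+\sum_i\epsilon_i\,N_{ij}(X,Y),
\]
where $\Lambda_j$ is linear and $N_j,N_{ij}$ are Lie series without linear term. The degree $d$ part
of such a series consists of brackets of at least two components of degrees $<d$. By induction on
$d$, it has degree $\leq d-2$ in $\epsilon$. Thus the $Y_j$ are tame.

The elements of $m_+(\pi)$ are fixed words in the generators. So $\varrho(M_\epsilon)X_l$ is tame, and
therefore so is $\varrho(M_\epsilon)h$ for each $h\in H$. It follows that $\sigma(M_\epsilon)$ is constant,
and that the component of $\varrho(M_\epsilon)$ which raises degrees by $d$ has degree $\leq d$ in
$\epsilon$, for every $d$. This property of operators is stable under sums and composition, so it
passes to $\delta=\log(\varrho\sigma^{-1})$. Finally, the alternating sum over $\{0,1\}^{k+1}$ of a
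polynomial of degree $\leq k$ is zero.
\end{proof}

\section{Rational abelian quotients}\label{sec:main}

In this section, we prove the theorem of Massuyeau and Sakasai \cite[Theorem 8.1]{MS}.

\subsection{The statement}

We add to it the values of the degree that our proof provides.

\begin{theorem}\label{thm:main}
Let $k=6$ if $g=1$. If $g\geq2$, let $k=8q$ for any odd $q\geq3$. There is a non-trivial invariant
$\widetilde I:\cob\to\Q$ such that:
\begin{itemize}
\item[(i)] $\widetilde I$ factors through $\Hcob$;
\item[(ii)] $\widetilde I(MN)=\widetilde I(M)+\widetilde I(N)$ for all $M,N\in\cob$;
\item[(iii)] $\widetilde I$ is zero on $\mcg$;
\item[(iv)] $\widetilde I$ is of finite type of degree exactly $k$, and $\widetilde I(M)$ depends only on the
action of $M$ on $\pi/\Gamma_{k+2}\pi$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:main}
The space $H_1(\Hcob;\Q)$ is non-zero for $g\geq1$, and infinite-dimensional for $g\geq2$.
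\end{cor}

The corollary follows because finite-type invariants of distinct degrees are linearly independent.

To prove the theorem, suppose that $\chi$ is a non-zero character of degree $k\geq3$, and put
\[
\widetilde I(M):=\chi(\delta_k(M)).
\]
Property (i) and the second half of (iv) hold by Section~\ref{subsec:classical}. Property (ii) follows
from \eqref{eq:ab}. By Proposition~\ref{prop:fti}, $\widetilde I$ has degree $\leq k$. Choose a tree $A$ with
$\chi(\eta(A))\neq0$. Theorem~\ref{thm:clasper} shows that $\widetilde I(M_A)\neq0$, and hence that $\widetilde I$ is
non-trivial and does not have degree $<k$.

For (iii), recall that $H_1(\mcg;\Z)$ is finite if $g\geq2$, and that $H_1(\mcg;\Q)$ is spanned by the
boundary twist if $g=1$ \cite{Kor}. This twist acts on $\pi$ as conjugation by
$[\partial\Sigma]^{\pm1}$. So its image under $\delta$ is $\pm\ad\omega$, which has degree $2\neq k$.

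It remains to find $\chi$.

\subsection{Proof of Theorem \ref{thm:main} in genus one}

As a module over $\Sp(H)=\mathrm{SL}_2(\Q)$, the space $\h_j$ is the kernel of the surjective bracket map
$H\otimes\Lie_{j+1}\to\Lie_{j+2}$. By Witt's formula, $\Lie_2,\Lie_3,\Lie_4,\Lie_5$ have dimensions $1,2,3,6$.
So $\h_1=\h_3=0$, and $\h_2$ is spanned by $\ad\omega$, which is central in $\h^+$. Therefore all
brackets of total degree $6$ vanish.

By Witt's formula again, the components of $\Lie$ of bidegrees $(4,3)$, $(5,2)$, $(4,4)$, $(5,3)$ in
$(a_1,b_1)$ have dimensions $5,3,8,7$. So the weight spaces of $\h_6$ of weights $0$ and $2$ have
dimensions $5+5-8=2$ and $5+3-7=1$. Hence $\h_6$ has a trivial summand, and the projection onto it is a
non-zero character. \qed

\subsection{Proof of Theorem \ref{thm:main} in higher genus}\label{subsec:higher}

Let $k=8q$, and let $f$ be the form of Section~\ref{subsec:f}. By \eqref{eq:cocycle} and
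Lemma~\ref{lem:f}\,(1),
\[
\chi:=f\circ\Tr:\h_k\longrightarrow\Q
\]
is a character. We show that it is not zero.

By Lemma~\ref{lem:u}\,(4), we have $f(e^{z_1}e^{z_2}e^{z_3}e^{z_4})\neq0$. So there is a word
\[
w=z_1^{n_1}z_2^{n_2}z_3^{n_3}z_4^{n_4}=h_1\cdots h_k
\]
with $f(w)\neq0$. Put $h_0:=a_2$ and $h_{k+1}:=b_2$. Consider the following tree, whose leaves are
numbered from $0$ to $k+1$:
\[
A:=\qquad
\begin{array}{ccccccccc}
 & & h_1 & & h_2 & & h_k & & \\
 & & | & & | & & | & & \\
h_0 & \text{---} & \bullet & \text{---} & \bullet & \text{---}\cdots\text{---} & \bullet & \text{---} & h_{k+1}
\end{array}
\]
We have $A_{k+1}=[\cdots[h_0,h_1],\dots,h_k]$ and $A_0=[h_1,\dots,[h_k,h_{k+1}]\cdots]$. In the notation of
\eqref{eq:tree}, this gives $P_{k+1,0}=w$ and $P_{0,k+1}=Sw$. For any two leaves $i<j$, we have
\[
P_{ji}=\pm X\,h_{i+1}\cdots h_{j-1}\,Y,\qquad P_{ij}=\pm Y\,h_{j-1}\cdots h_{i+1}\,X,
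\]
where $X\in\Lie$ is the branch to the left of the leaf $i$ (or $X=1$ if $i=0$), and $Y\in\Lie$ is the
branch to the right of the leaf $j$ (or $Y=1$ if $j=k+1$).

By Lemma~\ref{lem:f}\,(2), the form $f$ kills $P_{ij}$ and $P_{ji}$ unless all four vectors
$z_1,\dots,z_4$ occur among $h_{i+1},\dots,h_{j-1}$. If they do, then either $i=0$ or $h_i=z_1=a_1$, and
either $j=k+1$ or $h_j=z_4=a_2$. In these cases $h_i\cdot h_j=0$, except for $(i,j)=(0,k+1)$, where
$h_i\cdot h_j=1$. So \eqref{eq:tree} reduces to
\[
\chi(\eta(A))=f(Sw)-f(w)=-2f(w)\neq0 .
\]
This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Final remarks}

Kontsevich's theorem \cite{Ko,CV} states that, for $g$ large with respect to $n$, the space of characters
of degree $2n$ is dual to $H^{2n-1}(\Out(F_{n+1});\Q)$. The degree $2n-1$ is the virtual cohomological
dimension of this group. Section~\ref{subsec:higher} therefore also proves that
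\[
H^{8q-1}\big(\Out(F_{4q+1});\Q\big)\neq0\qquad\text{for every odd }q\geq3 .
\]
To our knowledge, rational classes in this top degree were previously known only in ranks $7$, $8$ and $9$,
by computer \cite{Ba,MSS18,GVW}. We do not know whether the character of degree $12$ of \cite{MSS18} can be
obtained from a function as simple as $u$.

\end{document}
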